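# Estimating the error variance when the coefficients cannot be estimated

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the number of features and the number of nonzero coefficients are both proportional to the sample size, neither the coefficients nor the mean of a linear model can be estimated consistently. For $p>n$, existing consistency results for the error variance in this regime rely on a random design or random coefficients. We show that such randomness is unnecessary. The basis is a general theorem: any average that a bounded number of matrix multiplications and coordinatewise Lipschitz operations would compute from the noiseless mean can be estimated consistently from one noisy observation. From it we obtain, design by design, the exact limiting minimax error for the variance over norm balls. This error is at most of the order of the square of the lasso's slow rate. We also construct an estimator that bounds the variance from above for every mean vector and is consistent whenever basis pursuit would stably recover sparse coefficients from noiseless data. The same condition makes the empirical distribution of the coefficients estimable. Finally, we show that noiseless identifiability alone is not sufficient, and that convergence in the general theorem can be as slow as any iterated logarithm.

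## 1 Introduction

Consider the linear model
$$
y\sim N(\mu,\sigma^2I_n),\qquad \mu=X\beta^*, \tag{1}
$$
with a deterministic design $X\in\mathbb R^{n\times p}$ and $p\ge n$. Confidence intervals, tuning rules and estimates of explained variation all require $\sigma^2$. If $X$ has rank $n$, there are no residual degrees of freedom, and the usual remedy is to start from a penalized fit.

The scaled lasso has error of order $\sigma^2(kn^{-1}\log p+n^{-1/2})$ under a compatibility condition, where $k$ is the number of nonzero coefficients (Sun & Zhang 2012). Yu & Bien (2019) removed all conditions on $X$ except column scaling. Their natural lasso, the optimal value of the lasso problem, has error of order
$$
\sigma\|\beta^*\|_1(n^{-1}\log p)^{1/2}+\sigma^2n^{-1/2}, \tag{2}
$$
and they left open whether this can be improved. In both results the leading term is a bound on the prediction error. Neither gives consistency when $p\asymp k\asymp n$ and the nonzero coefficients are of order $\sigma n^{-1/2}$, a regime in which $\mu$ itself cannot be estimated consistently.

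Consistent variance estimators do exist in this regime if one averages over the design (Bayati et al. 2013; Dicker 2014; Janson et al. 2017; Kong & Valiant 2018; Verzelen & Gassiat 2018; Li & Sur 2023) or over the coefficients (Jiang et al. 2016). Yan et al. (2026) estimate general averages of the coefficients when the design has a uniformly random eigenbasis. With no averaging, the results known to us concern the sparse sequence model (Cai & Jin 2010; Comminges et al. 2021) and its version with correlated noise (Wang et al. 2024). These correspond to designs of full column rank, in which every coefficient has a linear unbiased estimator. Maleki et al. (2026) list both functional estimation and the treatment of non-Gaussian designs among the main open directions in proportional asymptotics.

We study fixed designs and fixed coefficients with $p=O(n)$. Section 2 proves that the summaries which a first-order algorithm would compute from $\mu$ can be estimated from $y$, uniformly over $\mu$ and over the matrices involved. This suggests a way to estimate $\sigma^2$: remove a trial amount of noise, ask an algorithm whether what remains fits the model exactly, and report the smallest amount for which it does.

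Section 3 shows that this approach is asymptotically minimax over norm balls, with the exact constant for each design. Section 4 shows that it is consistent under linear sparsity, assuming no more of the design than the compatibility condition. Section 5 gives two lower bounds. Our results concern what is statistically possible; the constants are far too large for the estimators to be practical.

Throughout, $n\le p\le\gamma n$, every column satisfies $\|X_j\|_2^2=n$, and $\sigma^2\le V$. We write $Z$ for a standard Gaussian vector and
$$
P_tf(x)=E f(x+t^{1/2}Z),\qquad |v|_1=n^{-1}\|v\|_1,\qquad |v|_2=n^{-1/2}\|v\|_2 .
$$
A quantity is *bounded* if its bound depends only on the fixed constants of a statement, and not on $n$, $p$, $X$, $\mu$ or $\sigma$. An event has *overwhelming probability* if its probability is at least $1-Ce^{-n/C}$ with $C$ bounded. Upper bounds are stated for an arbitrary fixed accuracy $\eta>0$. Letting $\eta$ tend to zero slowly enough gives uniform consistency.

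## 2 Functionals of the noiseless mean

A *network of size $L$* maps $v^0=x\in\mathbb R^n$ to $v^L$ by the recursion
$$
v^l_j=\phi_{lj}\{(W_{l1}\bar v)_j,\ldots,(W_{lL}\bar v)_j\},\qquad \bar v=(v^0,\ldots,v^{l-1}),\qquad j=1,\ldots,m_l .
$$
Here $m_l\le Ln$, the matrices $W_{li}$ have operator norm at most $L$, and the functions $\phi_{lj}$ are $L$-Lipschitz. Nothing else is assumed about them. We call $\Phi(x)=n^{-1}\sum_jv_j^L$ a *network functional*. For example, a bounded number of iterative soft-thresholding steps with a matrix of bounded norm is a network, and the $|\cdot|_1$ norm of its output is a network functional.

Three elementary facts will be used repeatedly.

* A network functional is $Cn^{-1/2}$-Lipschitz, so $|P_t\Phi-\Phi|\le Ct^{1/2}$, with $C$ depending only on $L$.
* A Lipschitz function of boundedly many network functionals is a network functional. Indeed, a matrix with all entries $1/n$ has bounded norm and copies an average to $n$ coordinates.
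* For each $\epsilon\in(0,1]$ there is a network functional $\nu$ of bounded size with $|v|_2\le\nu(v)\le(1+\epsilon)|v|_2$ on vectors of length at most $\gamma n$. One takes $\nu(v)=|Gv|_1$, with $G$ a multiple of a typical Gaussian matrix having $O(n)$ rows (Figiel et al. 1977).

**Theorem 1.** *For all $L,V,\eta>0$ there is a constant $C$ with the following property. For every $n$, every network functional $\Phi$ of size $L$ and every $s\in[0,V]$, there is a statistic $\hat\Phi_s$ such that, if $y\sim N(\mu,\sigma^2I_n)$ with $\mu\in\mathbb R^n$ and $s\le\sigma^2\le V$, then*
$$
\operatorname{pr}\big\{|\hat\Phi_s(y)-P_{\sigma^2-s}\Phi(\mu)|>\eta\big\}\le2e^{-n/C}.
$$

With $s=\sigma^2$, the target is $\Phi(\mu)$. For smaller $s$, the statistic behaves as though the noise variance had been reduced by $s$. The mean may be arbitrarily large and may depend on the matrices.

For sums of functions of single coordinates, consistency goes back to Lepski et al. (1999) and Cai & Low (2011). Some structure is necessary, since at this noise level smoothness of any fixed order does not make a functional estimable (Koltchinskii & Zhilova 2021). Polynomial approximation, applied layer by layer, meets an obstacle. A matrix can concentrate the small errors of one layer on a few coordinates, where the polynomial of the next layer is huge.

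We avoid this by using approximations that have exactly unbiased estimators at every noise level. Given a nondecreasing function $\kappa:[0,\infty)\to(0,\infty)$, call $f:\mathbb R^n\to\mathbb R^m$ *$\kappa$-debiasable* if there are maps $f_t$, $t\ge0$, with
$$
f_0=f,\qquad P_{t-s}f_t=f_s\quad(s\le t),\qquad \operatorname{Lip}(f_t)\le\kappa(t).
$$
Lipschitz constants refer to Euclidean norms. Linear maps and concatenation preserve debiasability. The key result is that coordinatewise nonlinearities do so up to an arbitrarily small error.

**Lemma 2.** *For all $r,L,\epsilon$ and $\kappa$ there is a function $\kappa'$, not depending on $n$ or $m$, with the following property. If $f=(f^1,\ldots,f^m):\mathbb R^n\to(\mathbb R^r)^m$ is $\kappa$-debiasable and $\phi_1,\ldots,\phi_m:\mathbb R^r\to\mathbb R$ are $L$-Lipschitz, then some $\kappa'$-debiasable $g$ satisfies $|g^j(x)-\phi_j\{f^j(x)\}|\le\epsilon$ for all $x$ and $j$.*

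All proofs not given in the text are in the Appendices. The link between unbiased estimation and the backward heat equation is due to Kolmogorov (1950). We also use two devices found in Nemirovski (2000): splitting a Gaussian observation into independent copies, and estimating a Taylor expansion about a pilot by products of those copies. That method is normally applied with a consistent pilot; see Chang & Kuchibhotla (2026) for a recent treatment. Here the pilot is inconsistent. We control the remainder in Lipschitz norm, which allows the expansion to be applied to its own output infinitely often.

**Remark 3.** The statistic $\hat\Phi_s$ can be simulated to any fixed mean squared accuracy with a bounded number of Gaussian draws, coordinatewise operations and multiplications by the matrices $W_{li}$.

## 3 The error variance under an arbitrary design

Put $A=n^{-1/2}X$ and $\theta=n^{1/2}\beta$. Then $A$ has unit columns, $X\beta=A\theta$, $|\theta|_2=\|\beta\|_2$ and $|\theta|_1=n^{-1/2}\|\beta\|_1$. The next lemma says that networks can solve the noiseless fitting problem, however badly $A$ is conditioned.

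**Lemma 4.** *Fix $M,\epsilon>0$. For every design there are boundedly many networks $x\mapsto\{\theta_i(x),u_i(x)\}$, of bounded size, with $A\theta_i(x)+u_i(x)=x$ for all $x$ and with the following property. Whenever $x=A\theta^*+u^*$ with $|\theta^*|_2,|u^*|_2\le M$, some $i$ satisfies*
$$
|\theta_i(x)|_1\le|\theta^*|_1+\epsilon,\qquad |\theta_i(x)|_2\le|\theta^*|_2+\epsilon,\qquad |u_i(x)|_2\le|u^*|_2+\epsilon .
$$

Consider the class of means
$$
K=\{X\beta+u:\ \|\beta\|_1\le\rho n^{1/2},\ \|\beta\|_2\le M,\ |u|_2\le\tau\},
$$
where $\tau\ge0$ allows a departure from the linear model. Let $\|x\|_K=\inf\{t>0:x\in tK\}$ and
$$
\delta(K)=(E\|Z\|_K)^{-2}.
$$
This is essentially the largest variance of a Gaussian vector that fits inside $K$. Noise of that variance can be mistaken for signal. Asymptotically, there is no other obstacle.

**Theorem 5.** *Fix $\rho,M,V,r_0>0$ and $\tau\in[0,M]$. Uniformly over the designs for which $K\supseteq\{x:|x|_2\le r_0\}$,*
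$$
\inf_{\hat\sigma^2}\ \sup_{\mu\in K,\ \sigma^2\le V}E|\hat\sigma^2-\sigma^2|=\tfrac12\min\{V,\delta(K)\}+o(1)\qquad(n\to\infty).
$$

If $\tau>0$, every design satisfies the condition with $r_0=\tau$. If $\tau=0$, it suffices that the smallest eigenvalue of $XX^T/n$ be bounded away from zero. Bounding $\delta(K)$ gives a counterpart of (2) that needs no knowledge of $\|\beta^*\|_1$.

**Corollary 6.** *Fix $M,\eta>0$. For every design there is an estimator such that, whenever $\|\beta^*\|_2\le M$ in (1), with overwhelming probability*
$$
0\le\hat\sigma^2-\sigma^2\le C_0\|\beta^*\|_1^2\,\frac{\log(ep/n)}{n}+\eta,
$$
*where $C_0$ is a universal constant.*

Thus, for $\|\beta^*\|_1\asymp n^{1/2}$ and bounded $\|\beta^*\|_2$, the slow rate can be replaced by its square, with $\log(ep/n)$ in place of $\log p$. The variance is then easier to estimate than the mean. For example, take $X=n^{1/2}I_n$, $\tau=0$ and $\rho$ small. The limit in Theorem 5 is $\pi\rho^2/4$, whereas the minimax prediction error is at least of order $\sigma\rho$ (Donoho & Johnstone 1994). Because of the term $\eta$, the corollary does not supersede (2) when $n^{-1/2}\|\beta^*\|_1$ tends to zero quickly.

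## 4 The error variance under linear sparsity

### 4.1 Method formulation

A set of sparse combinations of columns has no interior, so Gaussian noise cannot be placed inside it. To exploit this, take the networks of Lemma 4 and a small $t>0$, and define
$$
\Phi(x)=\min_i\Big[\frac{\nu\{u_i(x)\}}{t}+\frac1n\sum_{j=1}^p\min\Big\{\frac{|\theta_{ij}(x)|}{t},1\Big\}\Big]. \tag{3}
$$
This network functional is a soft count of the columns used to represent $x$, divided by $n$. It cannot be much below one if $x$ still contains Gaussian noise.

Fix $c\in(0,1)$ and a grid $\mathcal G=\{0,h,2h,\ldots\}\cap[0,V]$. Our estimator is
$$
\hat\sigma^2=\hat s+\eta,\qquad \hat s=\min\{s\in\mathcal G:\hat\Phi_s(y)\le1-c/2\}, \tag{4}
$$
with $\hat s=V$ if the set is empty.

### 4.2 Theoretical results

Let $w$ be a function with $w(\epsilon)\to0$ as $\epsilon\to0$. Call $\beta^*$ *$(c,w)$-recoverable* for $X$ if it has at most $(1-c)n$ nonzero entries and, for all $\epsilon>0$ and all $\theta$,
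$$
|\theta|_1\le|\theta^*|_1+\epsilon,\quad |A(\theta-\theta^*)|_2\le\epsilon\quad\Longrightarrow\quad|\theta-\theta^*|_1\le w(\epsilon). \tag{5}
$$
This says that basis pursuit recovers this particular $\beta^*$ from noiseless data, with some modulus of continuity.

**Theorem 7.** *Fix $c,w,M$ and $\eta$. The tuning constants of (4) can be chosen so that, for every design, the following hold with overwhelming probability.*

1. *For every $\mu\in\mathbb R^n$, we have $\hat\sigma^2\ge\sigma^2$.*
2. *If $\mu=X\beta^*$, where $\beta^*$ is $(c,w)$-recoverable and $\|\beta^*\|_2\le M$, then $\hat\sigma^2\le\sigma^2+\eta$.*

The first statement addresses a concern stressed by Yu & Bien (2019), that underestimating $\sigma^2$ invalidates subsequent inference. If sparsity or (5) fails, our estimator remains conservative.

Let $S$ be the support of $\beta^*$. The compatibility condition with constant $\phi_0$ requires $\|\Delta_S\|_1\le|S|^{1/2}\|A\Delta\|_2/\phi_0$ whenever $\|\Delta_{S^c}\|_1\le3\|\Delta_S\|_1$ (Bühlmann & van de Geer 2011).

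**Corollary 8.** *The error variance is uniformly consistently estimable over all pairs $(X,\beta^*)$ that satisfy $|S|\le(1-c)n$, $\|\beta^*\|_2\le M$ and the compatibility condition with a fixed $\phi_0>0$.*

*Proof.* The hypotheses of (5) give $|\Delta_{S^c}|_1\le|\Delta_S|_1+\epsilon$ for $\Delta=\theta-\theta^*$. If $|\Delta_{S^c}|_1\le3|\Delta_S|_1$, then $|\Delta|_1\le4\epsilon/\phi_0$. Otherwise $|\Delta|_1\le2\epsilon$. So (5) holds with $w(\epsilon)=(2+4/\phi_0)\epsilon$. ∎

Under the same design condition, the bound for the scaled lasso gives consistency only when $|S|\log p=o(n)$. Corollary 8 covers, in particular, every restricted isometry design at linear sparsity, with coefficients that may be chosen after the design is seen.

The variance is not the only quantity that becomes accessible.

**Theorem 9.** *Under the conditions of Theorem 7(2), and with $\sigma$ unknown, each of the following can be estimated to within $\eta$ with overwhelming probability:*

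1. *the average $p^{-1}\sum_j\psi\{\hat\theta_j(y),\theta_j^*\}$, for any $1$-Lipschitz $\psi:\mathbb R^2\to\mathbb R$ and any estimator $\hat\theta$ with bounded Lipschitz constant;*
2. *the empirical distribution of $n^{1/2}\beta_1^*,\ldots,n^{1/2}\beta_p^*$, in the Wasserstein distance $W_1$.*

The first statement includes the realized $\ell_1$ loss of the elastic net with a fixed ridge penalty. Bayati et al. (2013) and Yan et al. (2026) obtain results of these two kinds for random designs.

## 5 Two lower bounds

One might hope to replace (5) by the requirement that $X\beta^*$ determine the sparse vector $\beta^*$. This is not possible, however small the fraction of nonzero coefficients.

**Proposition 10.** *For every $\alpha>0$ there are $\gamma$ and $M$ such that, for all large $n$, some design with every $n$ columns linearly independent satisfies*
$$
\inf_{\hat\sigma^2}\sup E|\hat\sigma^2-\sigma^2|\ge\tfrac12-o(1).
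$$
*The supremum is over $\sigma^2\in\{1,2\}$ and over $\beta^*$ with at most $\alpha n$ nonzero entries and $\|\beta^*\|_2\le M$.*

The proof combines lattice smoothing (Micciancio & Regev 2007) with expander codes (Sipser & Spielman 1996). Some restriction on $p$ is needed as well. For Gaussian designs with $p\ge n^3$, the lower bound of Verzelen & Gassiat (2018) rules out consistency when $k\log p\asymp n$.

The second result explains why Theorem 1 gives no useful rate. Let $\log_j$ denote the $j$-fold iterated logarithm.

**Proposition 11.** *For every $j\ge1$ there are $L$ and $c_j>0$ such that, for all large $n$, some network functional of size $L$ satisfies*
$$
\inf_{\hat\Phi}\sup_{\mu\in\mathbb R^n}E|\hat\Phi(y)-\Phi(\mu)|\ge c_j/\log_jn,\qquad y\sim N(\mu,I_n).
$$

The construction is a nested secret-sharing scheme, in the spirit of Bogdanov et al. (2016).

Several questions remain open. We do not know the optimal rate in Corollary 8, although orthogonal designs show that it is at best logarithmic (Comminges et al. 2021). In Proposition 10, $\gamma$ grows as $\alpha$ decreases, and we do not know whether a design condition is needed when $\gamma$ is fixed and $\alpha$ is small enough. It would also be of interest to remove the bound on $\|\beta^*\|_2$ from Corollary 6.

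# Appendices

We use two standard facts. By Gaussian concentration, a $\kappa$-Lipschitz real function of $Z$ differs from its mean by more than $t$ with probability at most $2\exp\{-t^2/(2\kappa^2)\}$. By Maurey's lemma (Pisier 1981), for every $k \ge 1$ the vector $A\theta$ is within $|\cdot|_2$-distance $|\theta|_1(n/k)^{1/2}$ of the span of some $k$ columns of $A$.

## A Proof of Lemma 2

No constant in this proof depends on $n$ or $m$. Let $\mathcal C(r,a)$ be the set of smooth $\phi:\mathbb R^r\to\mathbb R$ with $\sup_v\|D^l\phi(v)\|\le a^l$ for all $l\ge1$.

Convolve each $\phi_j$ with a sufficiently concentrated Schwartz kernel of integral one whose Fourier transform has compact support. This changes $\phi_j$ uniformly by as little as we wish and, by Bernstein's inequality, places it in some $\mathcal C(r,a)$. We may therefore assume that $\phi_j\in\mathcal C(r,a)$. Write
$$
\phi(f)=\{\phi_j(f^j)\}_{j\le m},\qquad \|e\|_*=\sup_x\|e(x)\|_\infty+\operatorname{Lip}(e).
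$$
Each $f_t=P_1f_{t+1}$ is smooth.

We need one inequality. Let $F=(F^1,\ldots,F^m)$ be a random smooth map with $\operatorname{Lip}(F)\le\lambda$, and let $e^j(x)=ER_j\{F^j(x)\}$. For a unit vector $b$, the Cauchy–Schwarz inequality gives
$$
\sum_j(\partial_be^j)^2\le\sum_jE\|\nabla R_j(F^j)\|^2\,E\|\partial_bF^j\|^2 .
$$
Since $\sum_j\|\partial_bF^j\|^2\le\lambda^2$,
$$
\operatorname{Lip}(e)\le\lambda\sup_{x,j}\big[E\|\nabla R_j\{F^j(x)\}\|^2\big]^{1/2}. \tag{6}
$$
Below, $\nabla R_j$ has polynomial growth and $F$ has Gaussian tails, so differentiation under the expectation is valid.

**Step 1: removing one unit of noise.** Fix $\epsilon'>0$ and an integer $d$. Let $\zeta_0\sim N(0,2I)$ and $\zeta_1,\ldots,\zeta_d\sim N(0,2dI)$ be independent. Then
$$
\bar\zeta=\zeta_0/2+\sum_{l\ge1}\zeta_l/(2d)
$$
is standard Gaussian and is independent of the differences $\xi_l=\zeta_l-\bar\zeta$.

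Let $\chi_B(u)=B\sin(u/B)$ act coordinatewise, let $\chi_\infty(u)=u$, and define
$$
\Psi_j^B(v_0,\ldots,v_d)=\phi_j(v_0)+\sum_{l=1}^d\frac1{l!}D^l\phi_j(v_0)\big[\chi_B(v_1-v_0),\ldots,\chi_B(v_l-v_0)\big],
$$
$$
G^B(x)=E\,\Psi^B\{f_2(x+\xi_0),f_{2d}(x+\xi_1),\ldots,f_{2d}(x+\xi_d)\}.
$$
For finite $B$, the Leibniz rule shows that $\Psi_j^B\in\mathcal C\{r(d+1),a'\}$, with $a'$ depending only on $r,a,d,B$. We claim that $d$ and a finite $B$ can be chosen, in terms of $r,a,\kappa,\epsilon'$ alone, so that
$$
\|P_1G^B-\phi(f)\|_*\le\epsilon'. \tag{7}
$$

We have $P_1G^B(x)=E\Psi^B(U_0,\ldots,U_d)$, where $U_0=f_2(x+\zeta_0)$ and $U_l=f_{2d}(x+\zeta_l)$. These vectors are independent, and each has mean $f(x)$.

First take $B=\infty$. Conditioning on $U_0$ and using multilinearity, the $j$th coordinate of $P_1G^\infty-\phi(f)$ equals $ER_j\{U_0^j,f^j(x)\}$, where
$$
R_j(v_0,v)=\sum_{l=0}^d\frac1{l!}D^l\phi_j(v_0)[(v-v_0)^{\otimes l}]-\phi_j(v).
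$$
Apply Taylor's theorem to $\phi_j$ and to $\nabla\phi_j$, and note that the derivative in $v_0$ telescopes. This gives
$$
|R_j|\le\frac{a^{d+1}\|v-v_0\|^{d+1}}{(d+1)!},\qquad \|\nabla R_j\|\le\frac{2a^{d+1}\|v-v_0\|^d}{d!}.
$$
By Gaussian concentration, the $L^q$ norm of $\|U_0^j-f^j(x)\|$ is at most $C\kappa(2)(rq)^{1/2}$. The important point is that $\kappa(2d)$ does not appear. Now (6), with $\lambda=2\kappa(2)$, yields
$$
\|P_1G^\infty-\phi(f)\|_*\le(C'd^{1/2})^{d+1}/d!,
$$
where $C'$ depends only on $r,a,\kappa(2)$. Fix $d$ so that this is at most $\epsilon'/2$.

Next, $|\chi_B(u)|\le|u|$, $|\chi_B'(u)|\le1$, $|\chi_B(u)-u|\le|u|^3/B^2$ and $|\chi_B'(u)-1|\le u^2/B^2$. Hence $\Psi_j^B-\Psi_j^\infty$ and its gradient are bounded by
$$
C(r,a,d)\,B^{-2}\Big(1+\sum_l\|v_l-v_0\|\Big)^{d+2}.
$$
The moments of $\|U_l^j-U_0^j\|$ are bounded in terms of $r,d,\kappa(2d)$, uniformly in $x$ and $j$. By (6), with $\lambda=(d+1)\kappa(2d)$, we get $\|P_1G^B-P_1G^\infty\|_*=O(B^{-2})$. Taking $B$ large proves (7).

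**Step 2: iteration.** Consider maps of the form
$$
G(x)=E\,\Psi\{f_{t_1}(x+\xi_1),\ldots,f_{t_q}(x+\xi_q)\}, \tag{8}
$$
with $\Psi_j\in\mathcal C(rq,a'')$ and $\xi=(\xi_1,\ldots,\xi_q)$ Gaussian. Such a map has Lipschitz constant at most $a''\sum_i\kappa(t_i)$.

For fixed $\xi$, the argument of $\Psi$ is debiasable as a function of $x$, with the bound $t\mapsto\sum_i\kappa(t_i+t)$. Apply Step 1 to it. The choices of $d$ and $B$ do not depend on $\xi$, so averaging over $\xi$ gives a map $G'$, again of the form (8), with $\|P_1G'-G\|_*\le\epsilon'$.

Starting from $G_0=\phi(f)$, we obtain maps $G_l$ of the form (8) with
$$
\|P_1G_{l+1}-G_l\|_*\le\epsilon2^{-l-1}.
$$
The Lipschitz constant of $G_l$ is bounded in terms of $l,r,a,\kappa,\epsilon$. Since $P_t$ does not increase $\|\cdot\|_*$, the limit
$$
g_t=\lim_{l\to\infty}P_{l-t}G_l
$$
exists uniformly in $x$. It satisfies $P_{t-s}g_t=g_s$, $\operatorname{Lip}(g_t)\le\operatorname{Lip}(G_{\lceil t\rceil})+\epsilon$ and $\|g_0-\phi(f)\|_*\le\epsilon$. ∎

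## B Proof of Theorem 1 and Remark 3

The identity map is debiasable. Suppose that the first $l-1$ layers have been replaced by debiasable maps. The inputs to layer $l$ are linear in these, so Lemma 2 replaces layer $l$ by a debiasable map, with error at most $\epsilon$ in each coordinate.

These errors propagate through the original layers, whose Lipschitz constants depend only on $L$. We thus obtain a $\kappa$-debiasable $g$ with $\sup_x|g(x)-v^L(x)|_2\le C_L\epsilon$, where $\kappa$ depends only on $L$ and $\epsilon$. Choose $\epsilon$ so that $\tilde\Phi=n^{-1}\sum_jg^j$ is uniformly within $\eta/2$ of $\Phi$.

Set $\hat\Phi_s=n^{-1}\sum_jg_s^j$. Since $P_{\sigma^2}g_s=P_{\sigma^2-s}g$, its expectation is $P_{\sigma^2-s}\tilde\Phi(\mu)$. Its Lipschitz constant is at most $(L/n)^{1/2}\kappa(V)$. Gaussian concentration proves the theorem.

For Remark 3, we show by induction over the layers that each $g_t$ can be simulated to any fixed accuracy in $E|\cdot|_2^2$, uniformly in $x$. The map $g_t$ is uniformly close to $P_{l-t}G_l$ for a bounded $l$, and the latter has the form (8). By Gaussian concentration, each coordinate of the vector under that expectation has bounded variance, so an average of boundedly many draws suffices. Since $\Psi$ is Lipschitz, the maps $f_{t_i}$ may be replaced by sufficiently accurate simulations. ∎

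## C Proof of Lemma 4

Let $B=(A,I_n)$. The projection onto $\{z=(\theta,u):Bz=x\}$ is
$$
\Pi_xz=(I-B^+B)z+B^+x .
$$
Both matrices have norm at most one, because $BB^T\succeq I$.

Let $\mathcal S$ denote soft thresholding. For $\omega=(a,a',\lambda)$ in $\Omega=[0,1]^2\times[0,18M^2/\epsilon]$, put $T_\omega(\theta,u)=\{a\mathcal S(\theta,\lambda),a'u\}$. Our networks are
$$
x\mapsto\Pi_xT_{\omega_l}\cdots\Pi_xT_{\omega_1}\Pi_x0,\qquad 0\le l\le N,
$$
where the $\omega$'s range over a grid of mesh $h$ in $\Omega$. All of them satisfy $A\theta+u=x$.

Given $z^*=(\theta^*,u^*)$, let
$$
\Theta=\{(\theta,u):|\theta|_1\le|\theta^*|_1+\epsilon/2,\ |\theta|_2\le|\theta^*|_2,\ |u|_2\le|u^*|_2\}.
$$
Consider the alternating projections $z_0=\Pi_x0$ and $z_{l+1}=\Pi_x\Pi_\Theta z_l$. Since $z^*$ lies in both sets,
$$
|z_{l+1}-z^*|_2^2\le|z_l-z^*|_2^2-|z_l-\Pi_\Theta z_l|_2^2,\qquad |z_0-z^*|_2^2\le2M^2 .
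$$
Thus $|z_l|_2\le3M$ for all $l$, and some $z_l$ with $l\le N$ is within $M(2/N)^{1/2}$ of $\Theta$.

By the optimality conditions, $\Pi_\Theta z_l=T_\omega z_l$ for some $a,a'\in[0,1]$ and $\lambda\ge0$, where $\lambda=0$ unless the $\ell_1$ constraint is active. If it is active, then, with $\theta$ the first component of $z_l$,
$$
\epsilon/2\le|\mathcal S(\theta,\lambda)|_1\le|\theta|_2^2/\lambda\le9M^2/\lambda .
$$
So $\omega\in\Omega$ in either case.

All the maps are nonexpansive, so rounding each $\omega$ to the grid moves $z_l$ by at most $Nh(3M+\gamma^{1/2})$. Choose $N$ and then $h$ so that the rounded iterate is within $\epsilon/(2\gamma^{1/2})$ of $\Theta$. The result follows from $|\theta|_1\le\gamma^{1/2}|\theta|_2$. ∎

## D Proof of Theorem 5 and Corollary 6

Write $\bar\delta=\min\{V,\delta(K)\}$ and fix $\epsilon\in(0,1)$.

**Lower bound.** Let $d=(1-\epsilon)^2\bar\delta$. The norm $\|\cdot\|_K$ is $(r_0n^{1/2})^{-1}$-Lipschitz and $E\|d^{1/2}Z\|_K\le1-\epsilon$. Hence $d^{1/2}Z\in K$ with overwhelming probability.

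Compare $\mu=0$, $\sigma^2=V$ with the mixture in which $\sigma^2=V-d$ and $\mu$ is $d^{1/2}Z$ conditioned to lie in $K$. The two laws of $y$ are at total variation distance $o(1)$. The minimax error is therefore at least $d/2-o(1)$.

**Upper bound.** With the networks of Lemma 4, define
$$
\Phi=\min_i\big[(|\theta_i|_1-\rho)_++\{\nu(\theta_i)-M\}_++\{\nu(u_i)-\tau\}_+\big].
$$
Lemma 4 gives $\Phi\le C_1\epsilon$ on $K$, with $C_1=2M+5$. Conversely, for any $x$, split the minimizing $u_i$ into two parts of $|\cdot|_2$ norm at most $\tau$ and $\Phi(x)$. This shows that
$$
\|x\|_K\le1+C_2\Phi(x),\qquad C_2=1/\min(\rho,M)+1/r_0 .
$$

Choose the mesh $h$ of $\mathcal G$ so that $|P_t\Phi-\Phi|\le\epsilon$ for $t\le h$. By Theorem 1, with overwhelming probability $|\hat\Phi_s-P_{\sigma^2-s}\Phi(\mu)|\le\epsilon$ for all $s\in\mathcal G$ with $s\le\sigma^2$. We work on this event. Let $\hat s$ be the smallest $s\in\mathcal G$ with $\hat\Phi_s\le(C_1+2)\epsilon$, or $V$ if there is none.

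If $\mu\in K$, the largest grid point not exceeding $\sigma^2$ is accepted, so $\hat s\le\sigma^2$.

Now let $\mu$ be arbitrary and suppose that $d=\sigma^2-\hat s>0$. By the triangle inequality and the symmetry of $Z$,
$$
d^{1/2}E\|Z\|_K\le E\|\mu+d^{1/2}Z\|_K\le1+C_2P_d\Phi(\mu)\le1+C_2(C_1+3)\epsilon .
$$
Also $d\le V$. Therefore, with $C_3$ independent of $\epsilon$,
$$
\sigma^2\le\hat s+(1+C_3\epsilon)\bar\delta\qquad\text{for every }\mu\in\mathbb R^n. \tag{9}
$$
For $\mu\in K$, the bounded estimator $\hat s+\bar\delta/2$ thus has expected error at most $\bar\delta/2+C_3V\epsilon+o(1)$. As $\epsilon$ is arbitrary, Theorem 5 follows.

**Corollary 6.** Let $\tau>0$ and $k=\lfloor c_0n/\log(ep/n)\rfloor$, where the universal constant $c_0$ ensures that $k\le n/4$ and $\binom pk\le e^{n/100}$. The probability that $Z$ is within $|\cdot|_2$-distance $1/2$ of a given span of $k$ columns is at most $e^{-n/7}$, by the chi-squared lower tail. So with probability tending to one, $Z$ is at distance at least $1/2$ from all these spans.

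By Markov's inequality, $\delta(K)^{1/2}Z/2\in K$ with probability at least $1/2$. By Maurey's lemma, every point of $K$ is within $\rho(n/k)^{1/2}+\tau$ of one of the spans. For large $n$, therefore,
$$
\delta(K)^{1/2}\le4\{\rho(n/k)^{1/2}+\tau\}. \tag{10}
$$

For each positive multiple $\rho$ of $\tau$ up to $\gamma^{1/2}M+\tau$, let $K_\rho$ be the corresponding class and construct $\hat s_\rho$ as above, with $C_3\epsilon\le1$. Put
$$
\hat\sigma^2=\min_\rho\{\hat s_\rho+2\delta(K_\rho)\}.
$$
By (9), $\hat\sigma^2\ge\sigma^2$. Some $\rho$ lies in $[|\theta^*|_1,|\theta^*|_1+\tau]$, and for it $\hat s_\rho\le\sigma^2$. The corollary follows from (10) on taking $\tau$ small. ∎

## E Proof of Theorem 7

We choose $t$ first, then the accuracy $\epsilon$ of Lemma 4, and then $h$.

Suppose that $\Phi(x)\le1-c/4$ in (3). For the minimizing $i$ we have $|u_i|_2\le t$. At most $(1-c/4)n$ entries of $\theta_i$ exceed $t$ in absolute value, and the remaining entries form a vector of $|\cdot|_1$ norm at most $t$. Apply Maurey's lemma to this vector with $k=\lfloor cn/8\rfloor$. For large $n$, it follows that $x$ is within distance $r=t(1+4c^{-1/2})$ of the span of at most $(1-c/8)n$ columns.

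Take $x=\mu+d^{1/2}Z$, with $\mu$ arbitrary and $d\ge\eta$. Each such span has codimension $q\ge cn/8$. The projection of $x$ onto its orthogonal complement has density at most $(2\pi\eta)^{-q/2}$, and a Euclidean ball of radius $rn^{1/2}$ there has volume at most $(2\pi er^2n/q)^{q/2}$. A union bound gives
$$
\operatorname{pr}\{\Phi(x)\le1-c/4\}\le2^p\{8er^2/(c\eta)\}^{cn/16}\le e^{-n},
$$
provided that $t$ is small in terms of $c,\eta,\gamma$. Since $\Phi\ge0$, for large $n$ and whatever the value of $\epsilon$,
$$
P_d\Phi(\mu)\ge1-c/3\qquad(\mu\in\mathbb R^n,\ d\ge\eta). \tag{11}
$$

Now let $\mu=A\theta^*$ be as in statement 2. By Lemma 4 with $u^*=0$, some $i$ has $|\theta_i|_1\le|\theta^*|_1+\epsilon$ and $|A(\theta_i-\theta^*)|_2=|u_i|_2\le\epsilon$. By (5),
$$
\Phi(\mu)\le1-c+\{2\epsilon+w(\epsilon)\}/t .
$$
Choose $\epsilon$ to make the last term at most $c/6$. Then choose $h$ so that $|P_d\Phi-\Phi|\le c/6$ for $d\le h$. This gives
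$$
P_d\Phi(\mu)\le1-2c/3\qquad(d\le h). \tag{12}
$$

Apply Theorem 1 with accuracy $c/7$ at all grid points $s\le\sigma^2$. By (11), no $s\le\sigma^2-\eta$ is accepted in (4), which proves statement 1. By (12), the largest grid point not exceeding $\sigma^2$ is accepted, which proves statement 2. ∎

## F Proof of Theorem 9

Fix a small $\epsilon>0$. Theorem 7 supplies $\hat s\in[\sigma^2-\epsilon^2/4,\sigma^2]$ with overwhelming probability, and $\hat s$ takes boundedly many values. By a union bound, it suffices to construct an estimator from a fixed $s$ in this interval.

Write $y=\mu'+s^{1/2}Z'$, where $\mu'=\mu+(\sigma^2-s)^{1/2}Z$ and $Z'$ is an independent standard Gaussian vector. With overwhelming probability, $|\mu'-\mu|_2\le\epsilon$. Draw $\xi\sim N(0,sI)$ and put
$$
y_0=y+\epsilon\xi,\qquad y_1=y-\xi/\epsilon .
$$
Given $(\mu',y_0)$, the law of $y_1$ is $N\{\mu',s(1+\epsilon^{-2})I\}$, whose variance is known. Applying Theorem 1 conditionally, we can estimate, to within $\epsilon$ and for every $i$,
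$$
|\theta_i(\mu')|_1,\qquad \nu\{u_i(\mu')\},\qquad p^{-1}\sum_j\psi\{\hat\theta_j(y_0),\theta_{ij}(\mu')\}.
$$
Among the $i$ whose second estimate is at most $5\epsilon$, select one with the smallest first estimate, and report its third estimate.

Lemma 4, with $u^*=\mu'-\mu$, shows that some $i$ qualifies and that the selected one satisfies
$$
|\theta_i|_1\le|\theta^*|_1+3\epsilon,\qquad |A(\theta_i-\theta^*)|_2\le7\epsilon .
$$
By (5), the error of the reported value is at most $\epsilon+w(7\epsilon)+\epsilon\operatorname{Lip}(\hat\theta)|\xi|_2$. Since $|\xi|_2\le2V^{1/2}$ with overwhelming probability, statement 1 follows.

For statement 2, the laws with second moment at most $M^2$ form a $W_1$-compact set. Take a finite $\eta/8$-net and, for each pair of its points, a $1$-Lipschitz function attaining their distance. Two laws in the set whose integrals of these functions agree to within $\eta/2$ are within $\eta$ of each other. Estimate the integrals to within $\eta/4$ by statement 1, and report any law in the set that matches the estimates to that accuracy. ∎

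## G Proof of Proposition 10

Let $m=\lfloor\alpha n/3\rfloor$. The standard random construction of expanders (Sipser & Spielman 1996) gives constants $d$ and $a>0$ and, for large $n$, a matrix $H\in\{0,1\}^{n\times m}$ with $d$ ones per row, such that any $k\le an$ rows meet more than $dk/2$ columns. Any such set of rows meets some column exactly once. Hence every nonzero $z$ with $H^Tz=0$ has more than $an$ nonzero entries.

Draw $(x,g)\in[0,1)^m\times\mathbb Z^n$ with density proportional to $\exp(-\|\mu\|_2^2/2)$, where $\mu=h(Hx+g)$, and let $y=\mu+Z$. The density of $y$ is proportional to
$$
e^{-\|y\|_2^2/4}\int\sum_ge^{-\|\mu-y/2\|_2^2}\,dx .
$$
Apply Poisson summation in $g$ and integrate over $x$. The density becomes proportional to
$$
e^{-\|y\|_2^2/4}\sum_{z\in\mathbb Z^n:\ H^Tz=0}e^{-\pi^2\|z\|_2^2/h^2}e^{-\pi\mathrm iz^Ty/h}.
$$
Let $\omega=\sum_{l\ne0}e^{-\pi^2l^2/h^2}$, and choose $h$ so that $\omega^a\le1/4$. The terms with $z\ne0$ then have total modulus at most $2^n\omega^{an}\le2^{-n}$. So the law of $y$ is within $o(1)$ of $N(0,2I_n)$ in total variation. The latter is the law under $\beta^*=0$ and $\sigma^2=2$.

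It remains to represent $\mu$ sparsely. With probability tending to one, $|\mu|_2\le|y|_2+|Z|_2\le3$, and then $|g|_2\le C=3/h+d$. Choose an integer $Q$ with $C^2/Q^2\le\alpha/3$, and divide the coordinates into consecutive blocks of length $\lceil4/\alpha\rceil$, the last possibly shorter. Let the columns of $A$ be, after normalization, the nonzero columns of $H$ and all nonzero vectors with entries in $\{-Q,\ldots,Q\}$ supported in one block. Then $n\le p\le\gamma n$ for a constant $\gamma$.

We use at most $m$ columns for $Hx$, one coordinate vector for each entry of $g$ exceeding $Q$ in absolute value, and one column per block for the rest of $g$. This gives $\mu=A\theta$ with at most $\alpha n$ nonzero entries and $|\theta|_2^2\le h^2(d+C^2)=:M^2$.

Condition the prior on $|g|_2\le C$. An arbitrarily small perturbation of the unit columns makes every $n$ of them linearly independent. Both changes alter the law of $y$ by $o(1)$, and the two-point argument completes the proof. ∎

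## H Proof of Proposition 11

Let $q(x)\propto\{\sin(x/6)/x\}^6$ be a probability density. Its characteristic function $\hat q$ vanishes outside $[-1,1]$. By Poisson summation, for every real $s$ the masses $q(v)$, $v\in s+\mathbb Z$, form a probability distribution whose characteristic function equals $\hat q$ on $[-1,1]$. Call a draw from it a *lift* of $s$. Lifts have mean zero and uniformly bounded fourth moments. Vectors are lifted independently in each coordinate.

**Encoding.** Take a small constant $\epsilon_j$ and put $\epsilon_{l-1}=\epsilon_l^2$. Define
$$
\zeta_j=\frac1{4n},\qquad \zeta_{l-1}=\frac{\epsilon_l^2}{20\log(1/\zeta_l)},\qquad T=\frac{C}{\zeta_0}=O(\log_jn),
$$
with $C$ a large universal constant. Let $m_l$ be a power of four with
$$
\epsilon_l/(20\zeta_{l-1})\le m_l^{1/2}\le\epsilon_l/(10\zeta_{l-1}).
$$
Since $m_l=O(\log^2n)$, we can arrange $n'\ge n/2$ of the coordinates into copies of an $m_1\times\cdots\times m_j$ array. The other coordinates have mean zero and are ignored. Let $H_l$ apply an orthogonal Hadamard matrix along axis $l$.

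Let all entries of $s^j$ equal $b$, where $b=1/4$ or $b=-1/4$. For $l=j,\ldots,1$, let $v^l$ be a lift of $s^l$ and set
$$
s^{l-1}=\epsilon_l(H_lv^l+\epsilon_l\xi^l),
$$
where $\xi^l$ has independent entries with density $q$. Finally, let $v^0$ be a lift of $s^0$ and put $\mu=v^0/T$.

**Decoding.** Let $\chi$ be the $1$-periodic, $1$-Lipschitz triangle wave with $\chi(x)=x$ on $[-1/4,1/4]$, so that $|\chi(x)-x|\le8x^2$. Define
$$
\hat v^0=T\mu,\qquad \hat v^l=H_l^T\chi(\hat v^{l-1})/\epsilon_l,\qquad \Phi(\mu)=(n'T)^{-1}\sum_i\chi(\hat v^j_i).
$$
Written in terms of $\hat v^l/T$, this is a network functional whose size depends only on $j$ and $\epsilon_j$.

Since $\chi(v^{l-1})=\chi(s^{l-1})$, the root mean squared error per coordinate of $\hat v^l$ satisfies $e_l\le e_{l-1}/\epsilon_l+C'\epsilon_l$, with $e_0=0$. Hence $e_l\le C'l\epsilon_l$. Choose $\epsilon_j$ so that $E|T\Phi(\mu)-b|\le1/16$.

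**Indistinguishability.** We claim that, given $s^l$, the data can be generated by a procedure that sees each $m_1\times\cdots\times m_l$ subarray of $s^l$ independently with probability at most $\zeta_l$, and sees nothing else.

For $l=0$, the subarrays are single entries. Let $\varphi$ be the $N(0,T^2)$ density, and let $p_s$ be the density of a lift of $s$ plus $N(0,T^2)$ noise. Then
$$
\int\sup_s|p_s-\varphi|\le\sum_{z\in\mathbb Z}\sup_{s\in[0,1]}q(s+z)\cdot2(1+|z|)\|\varphi'\|_{L^1}\le C/T=\zeta_0 .
$$
So the densities $p_s$ have a common component of mass at least $1-\zeta_0$, which proves this case.

For the induction step, any $\epsilon_lm_l^{1/2}$ or fewer entries of $s^{l-1}$ on one line along axis $l$ have a joint law that does not depend on $s^l$. To see this, evaluate the characteristic function of $H_lv^l+\epsilon_l\xi^l$ at a vector $\omega$ supported on those entries. It vanishes unless $\|\omega\|_\infty\le1/\epsilon_l$. In that case $\|H_l^T\omega\|_\infty\le1$, where all lifts have the same characteristic function.

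Different lines are independent. The procedure therefore needs to see a subarray of $s^l$ only if more than $\epsilon_lm_l^{1/2}$ of its $m_l$ slices are requested at level $l-1$. The expected number requested is at most a tenth of this threshold. By Chernoff's bound, the probability is at most $\exp(-\epsilon_lm_l^{1/2})\le\zeta_l$, which proves the claim.

Taking $l=j$, the laws of $y$ under the two values of $b$ are within $n\zeta_j=1/4$ in total variation. Every estimator therefore has average error at least
$$
\frac1T\Big(\frac14\cdot\frac34-\frac1{16}\Big)=\frac1{8T}.\qquad∎
$$

## References

Bayati, M., Erdogdu, M. A. & Montanari, A. (2013). Estimating LASSO risk and noise level. *Adv. Neural Inf. Process. Syst.* 26.

Bogdanov, A., Ishai, Y., Viola, E. & Williamson, C. (2016). Bounded indistinguishability and the complexity of recovering secrets. *CRYPTO 2016*.

Bühlmann, P. & van de Geer, S. (2011). *Statistics for High-Dimensional Data*. Springer.

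Cai, T. T. & Jin, J. (2010). Optimal rates of convergence for estimating the null density and proportion of nonnull effects in large-scale multiple testing. *Ann. Statist.* 38.

Cai, T. T. & Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.* 39.

Chang, W. & Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

Comminges, L., Collier, O., Ndaoud, M. & Tsybakov, A. B. (2021). Adaptive robust estimation in sparse vector model. *Ann. Statist.* 49.

Dicker, L. H. (2014). Variance estimation in high-dimensional linear models. *Biometrika* 101.

Donoho, D. L. & Johnstone, I. M. (1994). Minimax risk over $\ell_p$-balls for $\ell_q$-error. *Probab. Theory Related Fields* 99.

Figiel, T., Lindenstrauss, J. & Milman, V. D. (1977). The dimension of almost spherical sections of convex bodies. *Acta Math.* 139.

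Janson, L., Barber, R. F. & Candès, E. (2017). EigenPrism: inference for high dimensional signal-to-noise ratios. *J. R. Statist. Soc. B* 79.

Jiang, J., Li, C., Paul, D., Yang, C. & Zhao, H. (2016). On high-dimensional misspecified mixed model analysis in genome-wide association study. *Ann. Statist.* 44.

Kolmogorov, A. N. (1950). Unbiased estimates. *Izv. Akad. Nauk SSSR Ser. Mat.* 14.

Koltchinskii, V. & Zhilova, M. (2021). Efficient estimation of smooth functionals in Gaussian shift models. *Ann. Inst. H. Poincaré Probab. Statist.* 57.

Kong, W. & Valiant, G. (2018). Estimating learnability in the sublinear data regime. *Adv. Neural Inf. Process. Syst.* 31.

Lepski, O., Nemirovski, A. & Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113.

Li, Y. & Sur, P. (2023). Spectrum-aware debiasing: a modern inference framework with applications to principal components regression. arXiv:2309.07810.

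Maleki, A. et al. (2026). High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.

Micciancio, D. & Regev, O. (2007). Worst-case to average-case reductions based on Gaussian measures. *SIAM J. Comput.* 37.

Nemirovski, A. (2000). Topics in non-parametric statistics. *Lecture Notes in Math.* 1738. Springer.

Pisier, G. (1981). Remarques sur un résultat non publié de B. Maurey. *Séminaire d'Analyse Fonctionnelle 1980–1981*.

Sipser, M. & Spielman, D. A. (1996). Expander codes. *IEEE Trans. Inform. Theory* 42.

Sun, T. & Zhang, C.-H. (2012). Scaled sparse linear regression. *Biometrika* 99.

Verzelen, N. & Gassiat, E. (2018). Adaptive estimation of high-dimensional signal-to-noise ratios. *Bernoulli* 24.

Wang, Y., Yang, P. & Tsybakov, A. B. (2024). Minimax estimation of functionals in sparse vector model with correlated observations. arXiv:2407.14778.

Yan, S., Li, W. & Liu, J. S. (2026). Semiparametric inference for empirical coefficient functionals with inconsistent high-dimensional nuisance estimates. arXiv:2612.26386.

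Yu, G. & Bien, J. (2019). Estimating the error variance in a high-dimensional linear model. *Biometrika* 106. arXiv:1712.02412.
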